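\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\bP}{\mathbb P}
\newcommand{\bg}{\mathbf g}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\id}{\operatorname{id}}

\title[Rouquier dimension of Calabi--Yau hypersurfaces]{Frobenius splittings and the Rouquier dimension of Calabi--Yau hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth divisor in a globally $F$--regular projective variety of characteristic $p$. Under a splitting condition weaker than compatible Frobenius splitting, we construct a vector bundle from which every object of the derived category of $X$ is built with $\dim X$ cones. This proves Orlov's dimension conjecture for ordinary Calabi--Yau hypersurfaces in toric varieties in every positive characteristic. It also proves it for all smooth hypersurfaces of degree less than $2n+4$ in $\bP^{n+1}$ when $p$ exceeds an explicit bound, and for almost all reductions of smooth anticanonical divisors in Fano manifolds.
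\end{abstract}

\maketitle

\section{Introduction}

In this paper we prove D Orlov's conjecture on the dimension of derived categories \cite{orlov} for a class of varieties in positive characteristic which includes the Calabi--Yau hypersurfaces of toric mirror symmetry. Let $X$ be a smooth projective variety of dimension $n$, and write $D(X)$ for its bounded derived category of coherent sheaves. The \emph{Rouquier dimension} of $D(X)$ is the least $m$ for which there is an object $G$ that produces every other object by shifts, finite sums, summands and at most $m$ cones. Rouquier showed that this number lies between $n$ and $2n$ \cite{rouquier}. Orlov proved that it equals $n$ for curves, and conjectured that it always does.

For toric varieties the answer came from mirror symmetry. Abouzaid \cite{abouzaid} recovered the homogeneous coordinate ring of a smooth projective toric variety from the Floer cohomology of Lagrangian sections in its mirror. The picture which grew out of this work and that of Bondal led Hanlon, Hicks and Lazarev \cite{HHL}, and independently Favero and Huang \cite{FH}, to a proof of Orlov's conjecture for toric varieties. Abouzaid pointed to Calabi--Yau hypersurfaces as the next case for mirror symmetry, and homological mirror symmetry is now known for many of them, in characteristic zero and in almost all positive characteristics \cite{GHHPS}. We determine the Rouquier dimension of these hypersurfaces in positive characteristic.

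We work over an algebraically closed field $k$ of characteristic $p>0$, and $F$ denotes the absolute Frobenius. Recall that a normal projective variety $Z$ is \emph{globally $F$--regular} if for every effective Weil divisor $D$ there is an $e\geq1$ such that $\cO_Z\to F^e_*\cO_Z(D)$ splits.

\begin{defin}
An effective Cartier divisor $X\subset Z$ is \emph{half split} if the map $\cO_Z\to F^e_*\cO_Z(aX)$ splits for some $e\geq 1$ and some integer $a\geq p^e/2$.
\end{defin}

A divisor which is compatibly split by Frobenius satisfies this with $e=1$ and $a=p-1$. Our main result is the following:

\begin{thm}\label{main}
Let $Z$ be a globally $F$--regular projective variety, and let $X\subset Z$ be a smooth connected half split Cartier divisor of dimension $n\geq1$. There is a vector bundle $G$ on $X$ from which every object of $D(X)$ is built with at most $n$ cones. In particular, the Rouquier dimension of $D(X)$ is $n$.
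\end{thm}

\begin{cor}\label{examples}
Orlov's conjecture holds for $X$ in each of the following cases.
\begin{enumerate}
\item $X$ is a smooth connected anticanonical Cartier divisor in a projective toric variety, defined by a Laurent polynomial $w$ such that $w^{p-1}$ has non-zero constant term. This is a non-empty open condition on $w$ for every $p$.
\item $X\subset\bP^{n+1}$ is any smooth hypersurface of degree $d<2n+4$, the prime $p$ does not divide $2d$, and
\[(2n+4-d)\,p>(2n+3)\,d-2n-4.\]
For $d=n+2$ these conditions amount to $p>2n+1$.
\item $X$ is the geometric fibre, at a closed point of a suitable dense open set, of a model of a smooth connected divisor $X_{\mathbb C}$ in a complex projective manifold $Z_{\mathbb C}$ for which $-2K_{Z_{\mathbb C}}-X_{\mathbb C}$ is ample. For instance, $X_{\mathbb C}$ may be a smooth connected anticanonical divisor in any Fano manifold.
\end{enumerate}
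\end{cor}

So the conjecture holds for every smooth quartic surface when $p\geq7$, whether ordinary or not. When $p\geq 11$ it holds for every smooth quintic threefold, and for every smooth quintic surface, which is of general type. We do not prove the conjecture in general. Our argument uses Frobenius in an essential way, and it does not apply to hypersurfaces of arbitrarily large degree.

The paper is organized as follows. In Section 2 we reduce the problem to the vanishing of certain traces, and we show that a composite of $n+1$ ghost maps on $\bP^{n+1}$ can be truncated in a canonical way. In Section 3 we discuss splittings and deduce Corollary \ref{examples} from the theorem. In Section 4 we pull complexes back by Frobenius to a thickening of $X$ and push them forward to $\bP^{n+1}$, and we show that traces survive this process. That alone would bound the Rouquier dimension by $n+1$. In Section 5 we remove the last cone. The idea is that $n+1$ ghost maps lower the cohomological degree by $n+1$, while the Serre functor lowers it by only $n$. Rotating a chain of ghosts therefore moves its trace to ever lower degrees, where it must vanish.

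We now describe earlier work. Besides curves and toric varieties, the conjecture is known for affine varieties, quadrics and flag varieties of type $A$ \cite{rouquier}, for del Pezzo surfaces and some Fano threefolds \cite{BF}, for certain blow-ups of projective spaces \cite{pirozhkov}, and in further cases accessible through wrapped Fukaya categories \cite{BC}. The closest result to ours is due to Ballard, Favero and Katzarkov \cite[Theorem 1.6]{BFK}, who treated the product of the Fermat quartic surface with two Fermat elliptic curves. We do not know of an earlier proof for the general quartic surface or quintic threefold in any positive characteristic. Olander \cite{olander1} proved the analogue of the conjecture in which countably many generators are allowed. He also showed that the diagonal of a curve of positive genus cannot be built from exterior products with one cone \cite{olander2}. Since our theorem covers plane cubics, it cannot be proved by resolving the diagonal as in the toric case.

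Several of our ingredients are borrowed. The use of Frobenius pushforwards as generators goes back to Bondal in the toric case, and was developed for schemes of characteristic $p$ by Ballard, Iyengar, Lank, Mukhopadhyay and Pollitz \cite{BILMP}. Absorbing a discriminant into a Frobenius splitting is a standard device of tight closure theory \cite{HH}. Lemma \ref{transfer} is the classical annihilation by the Noether different, which was applied to generation problems by Iyengar and Takahashi \cite{IT}. Lemma \ref{section} is an instance of the relation between first order extensions and derived self-intersections studied by Arinkin and C\u ald\u araru \cite{AC}. Playing the Serre functor against the global dimension is reminiscent of Iyama's work on $\tau_n$--finite algebras \cite{iyama}.

\section{Ghost maps and traces}

All functors in this paper are derived. If $E$ is an effective divisor, we write $1_E\colon C\to C(E)$ for multiplication by its canonical section, and we keep the name of a morphism after twisting it by a line bundle when no confusion can arise.

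\subsection{Cycles of ghosts}

Let $X$ be a smooth projective variety of dimension $n$, and let $G\in D(X)$. Write $\langle G\rangle_1$ for the class of summands of finite sums of shifts of $G$. Write $\langle G\rangle_{m+1}$ for the class of summands of extensions of an object of $\langle G\rangle_1$ by an object of $\langle G\rangle_m$. Thus $G$ builds everything with $n$ cones when $D(X)=\langle G\rangle_{n+1}$. A morphism $g$ is a \emph{$G$--ghost} if $\Hom(G,g[l])=0$ for all $l$. The $G$--ghosts form an ideal.

Let $S=(-\otimes\omega_X)[n]$ be the Serre functor. Serre duality provides linear maps $\tr_A\colon\Hom(A,SA)\to k$ such that $(g,h)\mapsto\tr_A(hg)$ is a perfect pairing between $\Hom(A,A')$ and $\Hom(A',SA)$. They satisfy
\begin{equation}\label{cyclic}
\tr_A(h\circ g)=\tr_{A'}(Sg\circ h).
\end{equation}
Taking $A'=SA$ and $h=\id$ gives $\tr_{SA}(Sf)=\tr_A(f)$ for all $f\colon A\to SA$.

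\begin{defin}
A \emph{cycle of length $N$} is a chain of morphisms
\[A_0\xrightarrow{g_1}A_1\xrightarrow{g_2}\cdots\xrightarrow{g_N}A_N=SA_0 .\]
Its \emph{trace} is $\tr_{A_0}(g_N\cdots g_1)$.
\end{defin}

The next statement is the usual converse to the ghost lemma, combined with duality.

\begin{lem}\label{criterion}
If every cycle of $N$ $G$--ghosts has trace zero, then $D(X)=\langle G\rangle_N$.
\end{lem}
\begin{proof}
Given $A_0$, define $A_{j+1}$ to be the cone of the evaluation map
\[\bigoplus_l\Hom(G[l],A_j)\otimes G[l]\to A_j .\]
Each map $A_j\to A_{j+1}$ is a $G$--ghost. By the octahedral axiom, the fibre of the composite $f\colon A_0\to A_N$ lies in $\langle G\rangle_N$. For any $h\colon A_N\to SA_0$, composing the last ghost with $h$ gives a cycle of $N$ ghosts, so $\tr(hf)=0$. Hence $f=0$ by duality, and $A_0$ is a summand of the fibre of $f$.
\end{proof}

\subsection{Truncating a chain of ghosts}

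Let $N\geq2$ and $\cD=D(\bP^N)$. By Beilinson's theorem \cite{beilinson}, the bundle $\cO\oplus\cdots\oplus\cO(N)$ identifies $\cD$ with the bounded derived category of a finite dimensional algebra of global dimension $N$. We equip $\cD$ with the $t$--structure coming from this algebra, and write $C_{\leq i}$ and $C_{>i}$ for the truncations of $C$. We call a morphism of $\cD$ a \emph{ghost} if it is zero on all cohomology objects. Equivalently, it is a ghost for $\cO\oplus\cdots\oplus\cO(N)$. The bound on the global dimension says that
\begin{equation}\label{gap}
\Hom(C,C')=0\quad\text{if } C\in\cD^{\geq a},\ C'\in\cD^{\leq b}\text{ and }a-b>N .
\end{equation}

Let $g\colon C\to C'$ be a ghost. The composite $C_{\leq i}\to C'\to C'_{>i-1}$ is determined by $H^i(g)$, so it vanishes. Moreover $\Hom(C_{\leq i},C'_{>i-1}[-1])=0$. Hence $g$ induces a unique map $C_{\leq i}\to C'_{\leq i-1}$ compatible with the maps to $C'$. Composing these, a chain $\bg=(g_1,\dots,g_m)$ of ghosts $g_l\colon C_{l-1}\to C_l$ gives maps
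\[\bg_{\leq i}\colon (C_0)_{\leq i}\to (C_m)_{\leq i-m}.\]

\begin{lem}\label{extend}
If $m\geq N-1$, the map $\bg_{\leq i}$ extends to $C_0$. If $m=N$, any map $C_0\to(C_m)_{\leq i-m}$ is determined by its restriction to $(C_0)_{\leq i}$.
\end{lem}
\begin{proof}
The obstruction is a map from $(C_0)_{>i}[-1]\in\cD^{\geq i+2}$ to an object of $\cD^{\leq i-m}$, and it vanishes by \eqref{gap} when $m+2>N$. Two extensions differ by a map which factors through $(C_0)_{>i}\in\cD^{\geq i+1}$, and this vanishes when $m+1>N$.
\end{proof}

\begin{defin}
For a chain $\bg$ of $N$ ghosts, let $\tilde\bg_i\colon C_0\to(C_N)_{\leq i-N}$ be the unique extension of $\bg_{\leq i}$. Let $\bg^{(i)}\colon C_0\to C_N$ be its composite with the canonical map to $C_N$.
\end{defin}

\begin{prop}\label{trunc}
The maps $\bg^{(i)}$ have the following properties.
\begin{enumerate}
\item $\bg^{(i)}=0$ for $i\ll0$, and $\bg^{(i)}=g_N\cdots g_1$ for $i\gg0$.
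\item $(\bg[l])^{(i)}=\bg^{(i+l)}[l]$.
\item Let $\mathbf h$ be another chain of $N$ ghosts $h_l\colon C'_{l-1}\to C'_l$, and let $t_l\colon C_l\to C'_l$ satisfy $t_lg_l=h_lt_{l-1}$. Then $t_N\,\bg^{(i)}=\mathbf h^{(i)}\,t_0$.
\item Given a chain of $N+1$ ghosts $g_1,\dots,g_{N+1}$ and an integer $i$, there is a map $\kappa\colon C_1\to C_N$ such that
\[(g_1,\dots,g_N)^{(i)}=\kappa\, g_1\qquad\text{and}\qquad(g_2,\dots,g_{N+1})^{(i-1)}=g_{N+1}\,\kappa .\]
\end{enumerate}
\end{prop}
\begin{proof}
The first two statements are immediate from the definition.

For (3), the uniqueness of the maps induced by a single ghost shows that they commute with the truncations of the $t_l$. So $(t_N)_{\leq i-N}\,\tilde\bg_i$ and $\tilde{\mathbf h}_i\,t_0$ are two maps $C_0\to(C'_N)_{\leq i-N}$ with the same restriction to $(C_0)_{\leq i}$. They agree by \eqref{gap}, exactly as in Lemma \ref{extend}.

For (4), apply Lemma \ref{extend} to the $N-1$ ghosts in the middle. We obtain a map $\tilde\kappa\colon C_1\to(C_N)_{\leq i-N}$ which extends $(g_2,\dots,g_N)_{\leq i-1}$. The restriction of $\tilde\kappa g_1$ to $(C_0)_{\leq i}$ is $(g_1,\dots,g_N)_{\leq i}$, so $\tilde\kappa g_1$ is the unique extension of that map. Similarly, following $\tilde\kappa$ by the map $(C_N)_{\leq i-N}\to(C_{N+1})_{\leq i-N-1}$ induced by $g_{N+1}$ gives the unique extension of $(g_2,\dots,g_{N+1})_{\leq i-1}$. We take $\kappa$ to be the composite of $\tilde\kappa$ with the map to $C_N$.
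\end{proof}

\section{Half split divisors}

\subsection{Background}

We use three published facts. Globally $F$--regular varieties are Cohen--Macaulay, and projective toric varieties are globally $F$--regular \cite{HH,smith}. The third is the theorem of Schwede and Smith \cite[Theorem 5.1]{SS}. It concerns a projective klt pair $(Z,\Delta)$ of characteristic zero with $-K_Z-\Delta$ ample. For the fibres of a model over a dense open set of closed points, and for every effective divisor $D$ on such a fibre, it gives an $e$ such that $\cO_Z\to F^e_*\cO_Z(\lceil(p^e-1)\Delta\rceil+D)$ splits.

Note that a splitting of $\cO_Z\to F^e_*\cO_Z(D)$ restricts to a splitting for any smaller effective divisor.

\begin{lem}\label{absorb}
Let $X$ be half split in a globally $F$--regular variety $Z$. For every effective Weil divisor $D$ there is a power $q=p^e$, with $e\geq1$, such that
\[\cO_Z\to F^e_*\cO_Z(\lceil q/2\rceil X+D)\]
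splits.
\end{lem}
\begin{proof}
Choose $e_1$ such that $\cO_Z\to F^{e_1}_*\cO_Z(D)$ splits. Choose $e_2$ and $a\geq p^{e_2}/2$ such that $\cO_Z\to F^{e_2}_*\cO_Z(aX)$ splits. Tensor the first map with $\cO_Z(aX)$ and apply $F^{e_2}_*$. Both arrows in
\[\cO_Z\to F^{e_2}_*\cO_Z(aX)\to F^{e_1+e_2}_*\cO_Z(p^{e_1}aX+D)\]
then split, and $p^{e_1}a\geq p^{e_1+e_2}/2$.
\end{proof}

\subsection{Examples}

We check the hypotheses of Theorem \ref{main} in the three cases of Corollary \ref{examples}.

\begin{proof}[Proof of Corollary \ref{examples}, assuming Theorem \ref{main}]
(1) Let $\partial Z$ be the toric boundary, so that $X=\operatorname{div}(w)+\partial Z$. The formula
\[\varphi_0\Bigl(\sum_m c_m\chi^m\Bigr)=\sum_m c_{pm}^{1/p}\chi^m\]
defines an $\cO_Z$--linear map $F_*\cO_Z((p-1)\partial Z)\to\cO_Z$. Indeed, if $v$ is the primitive generator of a ray and $\langle pm,v\rangle\geq1-p$, then $\langle m,v\rangle\geq0$. So $g\mapsto\varphi_0(gw^{p-1})$ is a map $F_*\cO_Z((p-1)X)\to\cO_Z$. It takes $1$ to a global function, which must be the $p$th root of the constant term of $w^{p-1}$. Since $p-1\geq p/2$, the divisor $X$ is half split when this term is non-zero. The condition is open and holds for $w=1$.

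(2) Let $f\in k[x_0,\dots,x_{n+1}]$ be the equation of $X$, and let $I=(x_0^p,\dots,x_{n+1}^p)$. We first recall Fedder's criterion \cite{fedder}: if $f^a\notin I$, then $\cO\to F_*\cO(aX)$ splits. To see this, pick a monomial $x^m\notin I$ which occurs in $f^a$, and let $x^{m'}$ be the monomial with $x^mx^{m'}=(x_0\cdots x_{n+1})^{p-1}$. Let $\Theta$ be the additive operator which sends $c\,(x_0\cdots x_{n+1})^{p-1}x^{pl}$ to $c^{1/p}x^l$, and kills all other monomials. Then $g\mapsto\Theta(gf^ax^{m'})$ is a map $F_*\cO(aX)\to\cO$ which takes $1$ to a non-zero constant.

The following estimate is that of Bhatt and Singh \cite{BS}. Let $a\leq p-1$ be the largest integer with $f^a\notin I$. If $a=p-1$ we are done. Otherwise $p$ does not divide $a+1$. The ideal $I$ is stable under differentiation, so $f^a\,\partial f/\partial x_i\in I$ for all $i$. As $X$ is smooth and $p\nmid d$, the partial derivatives have no common zero in $\bP^{n+1}$. They therefore generate every form of degree greater than $(n+2)(d-2)$. But $f^ax^{m'}\notin I$, so
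\[(n+2)(p-1)-ad=\deg x^{m'}\leq(n+2)(d-2).\]
This says that $ad\geq(n+2)(p-d+1)$. The assumed inequality is equivalent to $(n+2)(p-d+1)>d(p-1)/2$. Hence $a>(p-1)/2$, and since $p$ is odd, $a\geq p/2$.

(3) Apply the theorem of Schwede and Smith to the pair $(Z_{\mathbb C},\frac12X_{\mathbb C})$. The reductions of $Z_{\mathbb C}$ are globally $F$--regular, and taking $D=X$ shows that $X$ is half split. Both properties pass to the algebraic closure of the residue field. Indeed, splittings extend along extensions of perfect fields, and every effective divisor over the closure is contained in one defined over the residue field.
\end{proof}

\section{Passing to projective space}

From now on $X\subset Z$ is as in Theorem \ref{main}, and $N=n+1=\dim Z$. Since $X$ is a smooth Cartier divisor, it lies in the smooth locus $U$ of $Z$. Let $\cT\subset D(Z)$ be the full subcategory of complexes whose cohomology is supported on $X$. It is equivalent to the corresponding subcategory of $D(U)$, so its objects can be twisted by line bundles on $U$.

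The line bundle $W=\omega_U(X)$ restricts to $\omega_X$. We fix effective Weil divisors $E_1$ and $E_2$ on $Z$ and an isomorphism $W\cong\cO_U(E_1-E_2)$, and we set $E=E_1+E_2$.

\subsection{A finite projection}

A general linear projection $\pi\colon Z\to\bP^N$ is finite and generically \'etale. It is flat because $Z$ is Cohen--Macaulay. We fix one.

\begin{lem}\label{transfer}
There are an effective Cartier divisor $D_0$ on $Z$ and additive maps
\[\Hom(\pi_*B,\pi_*B')\to\Hom(B,B'(D_0)),\qquad u\mapsto u^\sharp ,\]
for $B,B'\in\cT$, which commute with shifts and satisfy
\[\id^\sharp=1_{D_0},\qquad(\pi_*v'\circ u\circ\pi_*v)^\sharp=v'\circ u^\sharp\circ v\]
for all composable morphisms $v,v'$ of $\cT$.
\end{lem}
\begin{proof}
Let $\cS=\pi_*\cO_Z$, and let $h$ be a non-zero form on $\bP^N$ such that $\pi$ is \'etale over $\{h\neq0\}$. Over this open set, $\cS\otimes\cS$ has a section $\epsilon$ which satisfies $(a\otimes1)\epsilon=(1\otimes a)\epsilon$ for all $a\in\cS$, and which maps to $1$ under multiplication. After replacing $h$ by a power, $h\epsilon$ extends to a global section of $(\cS\otimes\cS)(\deg h)$. The sheaves $\cS$ and $\cS\otimes\cS$ are torsion free. So the extension satisfies the same relation, and it maps to $h$ under multiplication.

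Put $D_0=\operatorname{div}(\pi^*h)$, and write $h\epsilon=\sum a_l\otimes b_l$ locally. For any $\cS$--module $B$, the formula $x\mapsto\sum a_l\otimes b_lx$ defines a natural $\cS$--linear map
\[\epsilon_B\colon B\to(\pi^*\pi_*B)(D_0).\]
Its composite with the counit $\pi^*\pi_*B\to B$ is $1_{D_0}$. The functors $\pi_*$ and $\pi^*$ are exact, so $\epsilon_B$ is defined termwise on complexes and is natural on the derived category. Let $u^\sharp$ be the composite of $\epsilon_B$, of $\pi^*u$, and of the counit for $B'$.
\end{proof}

\subsection{A thickening of the divisor}

Set $D=D_0+E$, and choose $q=p^e$ as in Lemma \ref{absorb}. Let $j=\lfloor q/2\rfloor$, and let $i\colon Y\to U$ be the inclusion of the divisor $Y=jX$. The scheme-theoretic preimage of $X$ under $F^e$ is $qX$. Since $2j\leq q$, the map $F^e$ restricts to finite morphisms
\[\hat r\colon 2Y\to X\qquad\text{and}\qquad r=\hat r|_Y\colon Y\to X .\]
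These are not $k$--linear, but we will only use the additivity of the associated functors. The morphism $r$ is flat, because $Y$ is Cohen--Macaulay and $X$ is smooth of the same dimension.

The factor $\frac12$ in our hypothesis balances the two lemmas which follow. The first needs $Y$ to be thick enough, and the second needs it to be thin enough.

\begin{lem}\label{split}
The map $\cO_X\to r_*\cO_Y(D)$ which takes $1$ to $1_D$ has a left inverse $\bar\varphi$.
\end{lem}
\begin{proof}
We work on $U$. Let $\varphi\colon F^e_*\cO((q-j)X+D)\to\cO$ be the splitting given by Lemma \ref{absorb}. By the projection formula,
\[F^e_*\cO(D-jX)=\cO(-X)\otimes F^e_*\cO((q-j)X+D),\]
so $\varphi$ takes this subsheaf into $\cO(-X)$. Hence the restriction of $\varphi$ to $F^e_*\cO(D)$ descends to a map from $F^e_*\cO(D)/F^e_*\cO(D-jX)=r_*\cO_Y(D)$ to $\cO_X$. It takes $1_D$ to $1$.
\end{proof}

Define a functor
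\[B\colon D(X)\to\cT,\qquad B(A)=i_*r^*A .\]
We have $\hat r^*\omega_X=W^q|_{2Y}$. The projection formula therefore gives natural isomorphisms
\begin{equation}\label{serre}
B(SA)\cong W^q\otimes B(A)[n],\qquad S\,r_*C\cong r_*(W^q\otimes C)[n],
\end{equation}
where $C$ is any bounded coherent complex on $Y$.

\begin{lem}\label{section}
The counit $c_A\colon i^*B(A)\to r^*A$ has a section $s_A$ which is natural in $A$. Under \eqref{serre}, the map $s_{SA}$ corresponds up to sign to $W^q\otimes s_A[n]$.
\end{lem}
\begin{proof}
Consider the exact sequence
\[0\to\cO_Y(-Y)\to\cO_{2Y}\to\cO_Y\to0\]
of sheaves on $2Y$. Tensor its connecting morphism with the perfect complex $\hat r^*A$ and push forward to $U$. This gives a natural map
\[\delta_A\colon i_*r^*A\to B(A)(-Y)[1].\]
Since $Y$ is a Cartier divisor, the right adjoint of $i_*$ is $i^!=i^*(-)\otimes\cO(Y)[-1]$. So $\delta_A$ is adjoint to a natural map $s'_A\colon r^*A\to i^*B(A)$.

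We claim that $c_As'_A$ is an isomorphism. Suppose first that $A$ is a vector bundle. Then $c_A$ is an isomorphism on cohomology sheaves in degree $0$. In this degree, $s'_A$ is the connecting homomorphism
\[r^*A=\mathcal Hom(\cO_Y,i_*r^*A)\to\mathcal Ext^1\bigl(\cO_Y,i_*r^*A(-Y)\bigr)\cong r^*A\]
of the sequence $0\to r^*A(-Y)\to\hat r^*A\to r^*A\to0$. It is computed by lifting a local section to $\hat r^*A$ and multiplying by a local equation of $Y$. As $\hat r^*A$ is locally free on $2Y$, this is an isomorphism. The claim follows for every $A$ by the five lemma, because $cs'$ is a natural transformation of exact functors and vector bundles generate $D(X)$ as a triangulated category.

We set $s_A=s'_A(c_As'_A)^{-1}$. The map $\delta_A$, the adjunction and the counit all commute with tensoring by $W^q$. They commute with shifts up to sign. This gives the last assertion.
\end{proof}

\subsection{The trace}

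Define natural maps
\begin{align*}
\alpha_A&\colon A\longrightarrow r_*r^*A\xrightarrow{\;r_*s_A\;}r_*i^*B(A),\\
\beta_A&\colon r_*i^*\bigl(B(A)(D)\bigr)\xrightarrow{\;r_*c_A\;}r_*\bigl(r^*A(D)\bigr)=A\otimes r_*\cO_Y(D)\xrightarrow{\;\id\otimes\bar\varphi\;}A .
\end{align*}
By Lemmas \ref{split} and \ref{section},
\begin{equation}\label{retract}
\beta_A\circ r_*i^*(1_D)\circ\alpha_A=\id_A .
\end{equation}
For a morphism $u\colon B(A)\to B(SA)(D)$ in $\cT$ we put
\[\Tr_A(u)=\tr_A\bigl(\beta_{SA}\circ r_*i^*u\circ\alpha_A\bigr).\]

\begin{prop}\label{trace}
The maps $\Tr_A$ are additive and have the following properties.
\begin{enumerate}
\item $\Tr_A(1_D\circ B(f))=\tr_A(f)$ for every $f\colon A\to SA$.
\item $\Tr_A(u\circ B(g))=\Tr_{A'}(B(Sg)\circ u)$ for $g\colon A\to A'$ and $u\colon B(A')\to B(SA)(D)$.
\item $\Tr_{SA}(W^q\otimes u[n])=\pm\Tr_A(u)$, where we use \eqref{serre} to regard $W^q\otimes u[n]$ as a map $B(SA)\to B(S^2A)(D)$.
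\end{enumerate}
\end{prop}
\begin{proof}
The first statement follows from \eqref{retract} and the naturality of $\beta$.

For the second, put $h=\beta_{SA}\circ r_*i^*u\circ\alpha_{A'}$. By the naturality of $\alpha$ and $\beta$, the two sides are $\tr_A(hg)$ and $\tr_{A'}(Sg\circ h)$. These agree by \eqref{cyclic}.

For the third, the projection formula and Lemma \ref{section} show that \eqref{serre} identifies $\alpha_{SA}$ with $\pm S\alpha_A$, and $\beta_{S^2A}$ with $\pm S\beta_{SA}$. So the left hand side is the trace of $\pm S(\beta_{SA}\circ r_*i^*u\circ\alpha_A)$. We saw after \eqref{cyclic} that $S$ preserves traces.
\end{proof}

\section{The generator}

\subsection{Construction}

Let $\cM$ be the finite set of line bundles $\cO_U(aE_1-bE_2)$ with $0\leq a,b\leq q$. It contains $\cO_U$ and $W^q$. For $M\in\cM$ we consider the functor
\[\Phi_M\colon D(X)\to D(\bP^N),\qquad\Phi_M(A)=\pi_*(M\otimes B(A)),\]
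and we write $\Phi=\Phi_{\cO}$. By \eqref{serre},
\begin{equation}\label{shift}
\Phi(SA)\cong\Phi_{W^q}(A)[n].
\end{equation}
Since $r$ is finite and flat, the sheaves
\[G_{M,l}=\Bigl(r_*\bigl((M\otimes\pi^*\cO(-l))|_Y\bigr)\Bigr)^\vee\]
are vector bundles on $X$. Our generator is
\[G=\bigoplus_{M\in\cM}\ \bigoplus_{l=0}^N G_{M,l}.\]

\begin{lem}\label{ghosts}
If $g$ is a $G$--ghost, then $\Phi_M(g)$ is a ghost on $\bP^N$ for every $M\in\cM$, and so is $\Phi(Sg)$.
\end{lem}
\begin{proof}
The projection formula gives natural isomorphisms of abelian groups
\[\Hom(\cO(l),\Phi_M(A)[m])\cong H^m\bigl(Y,M\otimes\pi^*\cO(-l)\otimes r^*A\bigr)\cong\Hom(G_{M,l},A[m]).\]
This proves the first assertion. The second follows from \eqref{shift}.
\end{proof}

\subsection{Independence of the twist}

Fix a cycle $A_0\xrightarrow{g_1}\cdots\xrightarrow{g_N}A_N=SA_0$ of $G$--ghosts. For $M\in\cM$, the maps $\Phi_M(g_l)$ form a chain $\bg_M$ of $N$ ghosts on $\bP^N$. We apply Lemma \ref{transfer} to the truncation $\bg_M^{(i)}$ and remove the twist by $M$. This gives maps
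\[u_M(i)=M^{-1}\otimes\bigl(\bg_M^{(i)}\bigr)^\sharp\colon B(A_0)\to B(SA_0)(D_0).\]

\begin{lem}\label{twist}
The map $1_E\circ u_M(i)\colon B(A_0)\to B(SA_0)(D)$ does not depend on $M\in\cM$.
\end{lem}
\begin{proof}
It suffices to compare $M$ with $M'=M(E_a)$, where $a\in\{1,2\}$ and both bundles lie in $\cM$. Multiplication by $t=1_{E_a}$ is a natural transformation $\Phi_M\to\Phi_{M'}$. By Proposition \ref{trunc}(3),
\[\pi_*t\circ\bg_M^{(i)}=\bg_{M'}^{(i)}\circ\pi_*t .\]
Lemma \ref{transfer} turns this into
\[t\circ\bigl(M\otimes u_M(i)\bigr)=\bigl(M'\otimes u_{M'}(i)\bigr)\circ t .\]
Multiplication by a section commutes with every morphism of $\cT$, so the right hand side equals $t\circ(M\otimes u_{M'}(i))$. Hence $1_{E_a}\circ u_M(i)=1_{E_a}\circ u_{M'}(i)$. The lemma follows because $E\geq E_a$.
\end{proof}

\subsection{Completing the argument}

We will show that the cycle fixed above has trace zero. Continue it by setting $A_{N+l}=SA_l$ and $g_{N+l}=Sg_l$ for $1\leq l\leq N$. By Lemma \ref{ghosts}, all the maps $\Phi(g_1),\dots,\Phi(g_{2N})$ are ghosts. For $0\leq m\leq N$, let
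\[\mathbf c_m=\bigl(\Phi(g_{m+1}),\dots,\Phi(g_{m+N})\bigr).\]
This is a chain of $N$ ghosts from $\Phi(A_m)$ to $\Phi(SA_m)$. We define
\[\nu_m(i)=\Tr_{A_m}\Bigl(1_E\circ\bigl(\mathbf c_m^{(i)}\bigr)^\sharp\Bigr)\in k .\]
One may think of $\nu_m(i)$ as the part of the trace which is carried by degrees at most $i$. Indeed, Proposition \ref{trunc}(1), Lemma \ref{transfer} and Proposition \ref{trace}(1) give
\begin{equation}\label{ends}
\nu_0(i)=0\ \text{ for } i\ll0,\qquad\nu_0(i)=\tr_{A_0}(g_N\cdots g_1)\ \text{ for }i\gg0 .
\end{equation}

We first rotate the cycle by one step. Let $0\leq m<N$. By Proposition \ref{trunc}(4), there is a map $\kappa\colon\Phi(A_{m+1})\to\Phi(SA_m)$ such that
\[\mathbf c_m^{(i)}=\kappa\circ\Phi(g_{m+1}),\qquad\mathbf c_{m+1}^{(i-1)}=\Phi(Sg_{m+1})\circ\kappa .\]
Put $u=1_E\circ\kappa^\sharp$. Lemma \ref{transfer} and Proposition \ref{trace}(2) give
\[\nu_m(i)=\Tr_{A_m}\bigl(u\circ B(g_{m+1})\bigr)=\Tr_{A_{m+1}}\bigl(B(Sg_{m+1})\circ u\bigr)=\nu_{m+1}(i-1).\]
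After $N$ steps we obtain
\begin{equation}\label{rotate}
\nu_0(i)=\nu_N(i-N).
\end{equation}

On the other hand, \eqref{shift} identifies the chain $\mathbf c_N$ with $\bg_{W^q}[n]$. By Proposition \ref{trunc}(2),
\[\bigl(\mathbf c_N^{(i)}\bigr)^\sharp=W^q\otimes u_{W^q}(i+n)[n].\]
Proposition \ref{trace}(3) and Lemma \ref{twist} now show that
\begin{equation}\label{period}
\nu_N(i)=\pm\Tr_{A_0}\bigl(1_E\circ u_{W^q}(i+n)\bigr)=\pm\Tr_{A_0}\bigl(1_E\circ u_{\cO}(i+n)\bigr)=\pm\nu_0(i+n).
\end{equation}

Since $N=n+1$, Equations \eqref{rotate} and \eqref{period} combine to give
\[\nu_0(i)=\pm\nu_0(i-1)\qquad\text{for all }i.\]
By the first half of \eqref{ends}, $\nu_0$ vanishes identically. By the second half, the trace of the cycle is zero.

Lemma \ref{criterion} therefore yields $D(X)=\langle G\rangle_{n+1}$, so the Rouquier dimension of $D(X)$ is at most $n$. It is at least $n$ by Rouquier's lower bound \cite[Section 7]{rouquier}. This proves Theorem \ref{main}.

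\begin{rem}
Let $\rho\colon X\to X'$ be a finite surjective morphism of degree prime to $p$ onto a smooth projective variety, with $X$ as in Theorem \ref{main}. Every $A\in D(X')$ is a summand of $\rho_*\rho^*A$, which lies in $\langle\rho_*G\rangle_{n+1}$. So Orlov's conjecture holds for $X'$ as well. For $p\geq11$ this covers the quotients of smooth quintic threefolds by free actions of groups of order prime to $p$, and the Godeaux surfaces obtained from smooth quintic surfaces by a free action of $\mathbb Z/5$.
\end{rem}

\begin{thebibliography}{99}

\bibitem{abouzaid} M Abouzaid, \emph{Homogeneous coordinate rings and mirror symmetry for toric varieties}, Geom. Topol. 10 (2006) 1097--1156

\bibitem{AC} D Arinkin, A C\u ald\u araru, \emph{When is the self-intersection of a subvariety a fibration?}, Adv. Math. 231 (2012) 815--842

\bibitem{BC} S Bai, L C\^ot\'e, \emph{On the Rouquier dimension of wrapped Fukaya categories and a conjecture of Orlov}, arXiv:2110.10663

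\bibitem{BF} M Ballard, D Favero, \emph{Hochschild dimensions of tilting objects}, arXiv:0905.1444

\bibitem{BFK} M Ballard, D Favero, L Katzarkov, \emph{A category of kernels for equivariant factorizations, II: further implications}, arXiv:1310.2656

\bibitem{BILMP} M Ballard, S Iyengar, P Lank, A Mukhopadhyay, J Pollitz, \emph{High Frobenius pushforwards generate the bounded derived category}, arXiv:2303.18085

\bibitem{beilinson} A Beilinson, \emph{Coherent sheaves on $\mathbf P^n$ and problems in linear algebra}, Funktsional. Anal. i Prilozhen. 12 (1978) 68--69

\bibitem{BS} B Bhatt, A Singh, \emph{The $F$--pure threshold of a Calabi--Yau hypersurface}, Math. Ann. 362 (2015) 551--567

\bibitem{FH} D Favero, J Huang, \emph{Rouquier dimension is Krull dimension for normal toric varieties}, arXiv:2302.09158

\bibitem{fedder} R Fedder, \emph{$F$--purity and rational singularity}, Trans. Amer. Math. Soc. 278 (1983) 461--480

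\bibitem{GHHPS} S Ganatra, A Hanlon, J Hicks, D Pomerleano, N Sheridan, \emph{Homological mirror symmetry for Batyrev mirror pairs}, arXiv:2406.05272

\bibitem{HHL} A Hanlon, J Hicks, O Lazarev, \emph{Resolutions of toric subvarieties by line bundles and applications}, arXiv:2303.03763

\bibitem{HH} M Hochster, C Huneke, \emph{Tight closure and strong $F$--regularity}, M\'em. Soc. Math. France 38 (1989) 119--133

\bibitem{iyama} O Iyama, \emph{Cluster tilting for higher Auslander algebras}, Adv. Math. 226 (2011) 1--61

\bibitem{IT} S Iyengar, R Takahashi, \emph{Annihilation of cohomology and strong generation of module categories}, Int. Math. Res. Not. (2016) 499--535

\bibitem{olander1} N Olander, \emph{The Rouquier dimension of quasi-affine schemes}, preprint

\bibitem{olander2} N Olander, \emph{The diagonal dimension of curves}, preprint

\bibitem{orlov} D Orlov, \emph{Remarks on generators and dimensions of triangulated categories}, Mosc. Math. J. 9 (2009)

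\bibitem{pirozhkov} D Pirozhkov, \emph{Rouquier dimension of some blow-ups}, arXiv:1908.08283

\bibitem{rouquier} R Rouquier, \emph{Dimensions of triangulated categories}, J. K-Theory 1 (2008) 193--256

\bibitem{SS} K Schwede, K Smith, \emph{Globally $F$--regular and log Fano varieties}, Adv. Math. 224 (2010) 863--894

\bibitem{smith} K Smith, \emph{Globally $F$--regular varieties: applications to vanishing theorems for quotients of Fano varieties}, Michigan Math. J. 48 (2000) 553--572

\end{thebibliography}

\end{document}
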